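\documentclass[12pt]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{results}{Main results}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Bor}{\mathbf{B}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Supp}{Supp}
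\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Sharp restriction theorems for semistable sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be a pure sheaf of dimension $d$ and rank $r$ on a projective scheme in characteristic zero, semistable for the Hilbert polynomial truncated at level $\ell<d$. If $q$ is a prime power with $\binom{q+d-\ell}{q}>r$, we show that $E$ stays semistable on a general hypersurface of any degree $\geq q$. The inequality cannot be weakened, and it follows that the optimal degree is asymptotic to $((d-\ell)!\,r)^{1/(d-\ell)}$. For Gieseker-semistability we show that the optimal degree is exactly $r$, in every dimension.
\end{abstract}

\section{Introduction}

A restriction theorem says that a semistable sheaf is still semistable on a general hypersurface of high degree. This paper is about how high the degree has to be.

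For slope-semistable torsion-free sheaves of rank $r$ on a smooth projective variety $X$ of dimension $d$, the question has a long history. Maruyama \cite{Ma} showed that degree one is enough if $r<d$. Mehta and Ramanathan \cite{MR} treated all ranks, without a bound. In characteristic zero Flenner \cite{Fl} obtained a bound of order $(r^2\deg X)^{1/(d-1)}$. Balaji and Koll\'ar \cite{BK} raised the problem of finding optimal bounds, and of removing $\deg X$ from this one. The bounds of Langer \cite{La04,La10,La26} cover positive characteristic as well, and depend on the discriminant of the sheaf.

Pavel \cite{P22} extended the theorem of Mehta and Ramanathan to $\ell$-semistability, which interpolates between slope-semistability ($\ell=1$) and Gieseker-semistability ($\ell=d$). He proved that, for $\ell<d$, an $\ell$-(semi)stable torsion-free sheaf on a smooth variety is $\ell$-(semi)stable on a general divisor of degree $a\gg0$. He asked for an effective bound, and conjectured the same statement for pure sheaves, having settled the case $\ell=1$ over $\mathbb C$ in \cite{P21}.

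\begin{results}
Let $X$ be a projective scheme over an algebraically closed field $k$ of characteristic zero, with an ample and globally generated line bundle $\cO_X(1)$. The scheme may be singular, reducible or non-reduced. For a pure sheaf $E$ on $X$ put
\[
r(E)=\max\{\length_{\cO_{X,\eta}}E_\eta : \eta \text{ a generic point of }\Supp E\}.
\]
For a torsion-free sheaf on an integral scheme this is the rank. We count $1$ among the prime powers.

\begin{theorem}\label{thm:main}
Let $E$ be an $\ell$-semistable sheaf of dimension $d>\ell$ on $X$ with $r(E)\leq r$. Assume that one of the following holds:
\begin{enumerate}[(1),nosep]
\item $a\geq q$ for some prime power $q$ with $\binom{q+d-\ell}{q}>r$;
\item $a\geq r$.
\end{enumerate}
Then $E|_D$ is $\ell$-semistable for a general $D\in|\cO_X(a)|$.
\end{theorem}

\begin{theorem}\label{thm:sharp}
For all $d>\ell\geq1$ and $a\geq1$ there is an $\ell$-stable torsion-free sheaf of rank $\binom{a+d-\ell}{a}$ on $\PP^d$ which is not $\ell$-semistable on any hypersurface of degree at most $a$.
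\end{theorem}

The bound in Theorem~\ref{thm:main} involves neither $X$ nor the Chern classes of $E$. Its case $q=\ell=1$ is Maruyama's theorem in characteristic zero. Write $a_{\rm opt}(r,d,\ell)$ for the least positive integer such that the conclusion of Theorem~\ref{thm:main} holds for all $a\geq a_{\rm opt}$, all $X$ and all $E$.

\begin{cor}\label{cor:optimal}
Let $b$ be the least positive integer with $\binom{b+d-\ell}{b}>r$. Then $a_{\rm opt}(r,d,\ell)$ lies between $b$ and the least prime power $\geq b$. It equals $b$ if $b$ is a prime power or if $\ell=d-1$. For fixed $d>\ell$,
\[
a_{\rm opt}(r,d,\ell)\sim\big((d-\ell)!\;r\big)^{1/(d-\ell)}\qquad(r\to\infty).
\]
\end{cor}

\begin{cor}\label{cor:gieseker}
A Gieseker-semistable sheaf $E$ of dimension $d\geq2$ is Gieseker-semistable on a general hypersurface of any degree $a\geq r(E)$. For all $d,r\geq2$ this fails in degree $r-1$ for some Gieseker-stable sheaf of rank $r$ on $\PP^d$.
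\end{cor}

In particular we obtain the semistable half of Pavel's conjecture in characteristic zero. We do not treat $\ell$-stability or positive characteristic. We also fall short of the following statement, which we prove when $a$ is a prime power and when $\ell=d-1$.

\begin{conjecture}
The conclusion of Theorem~\ref{thm:main} holds whenever $\binom{a+d-\ell}{a}>r$.
\end{conjecture}

The proof tests semistability on the most degenerate hypersurface, the $a$-fold hyperplane $aH$. Two specializations reduce the problem to a sheaf of rank $\leq r$ on $\PP^d$ that is equivariant under a Borel subgroup. If $a=q$ is a power of a prime $p$, we reduce this sheaf modulo that particular prime. The scheme $qH$ then acquires an action of a Frobenius kernel, which forces its maximal destabilizing subsheaf to come from $\PP^d$. The binomial coefficient enters as a lower bound for the dimension of certain representations of a Heisenberg algebra.

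Several ingredients have precedents. Non-reduced divisors appear in the restriction theorem of \cite{La10}, and the use of finite projections to study pure sheaves goes back to Simpson and Le Potier. Degeneration to a Borel-fixed point is Hartshorne's method for the Hilbert scheme \cite{Ha}; for torus-fixed sheaves see \cite{Ko,Ti}. Our modifications of lattices follow Langton \cite{Lt}. The threshold has the same form as in the Eakin--Sathaye theorem on reductions of ideals \cite{ES}, although we do not use that theorem.
\end{results}

\section{Preliminaries}

Throughout we fix $d>\ell\geq1$ and put $m=d-\ell$. In this section the ground field $\kappa$ is arbitrary.

For a sheaf $G$ of dimension $e\geq\ell$, with Hilbert polynomial $\alpha(G)T^e/e!+\cdots$, let $P_\ell(G)$ be this polynomial modulo terms of degree $<e-\ell$, and let $p_\ell(G)=P_\ell(G)/\alpha(G)$. We call $\alpha(G)$ the multiplicity. Truncated polynomials are ordered lexicographically.

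\begin{definition}
The sheaf $G$ is \emph{$\ell$-semistable} if it is pure and $p_\ell(F)\leq p_\ell(G)$ for all non-zero $F\subset G$. It is \emph{$\ell$-stable} if, in addition, the inequality is strict when $\alpha(F)<\alpha(G)$.
\end{definition}

\subsection*{Standard facts}

We use the following without further mention; see \cite[Sects.~1.3, 1.6, 2.3]{HL} and \cite[Sect.~2]{P22}. A pure sheaf $G$ has a unique $\ell$-Harder--Narasimhan filtration. It commutes with field extensions, and each of its steps $F$ satisfies $\Hom(F,G/F)=0$. Its first step is the maximal destabilizing subsheaf. Moreover, $\ell$-semistability is open in flat families.

For sheaves of dimension $d-1$ the truncation discards the terms of degree $\leq m-2$. If $G$ has dimension $d$ and $D$ is a $G$-regular hypersurface of degree $a$, then
\[
p_\ell(G|_D)(T)=\tfrac1a\big(p_\ell(G)(T)-p_\ell(G)(T-a)\big).
\]
As $m\geq1$, the difference $p_\ell(G|_D)-p_\ell(G'|_D)$ has the same sign as $p_\ell(G)-p_\ell(G')$ for any two such sheaves.

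\begin{lemma}\label{lem:rigid}
Let a connected algebraic group scheme $\Gamma$, possibly non-reduced, act on a projective scheme and on a pure sheaf $G$ over it. Then each step $F$ of the $\ell$-Harder--Narasimhan filtration of $G$ is $\Gamma$-invariant.
\end{lemma}
\begin{proof}
Since $\Hom(F,G/F)=0$, the point $[F]$ of the Quot scheme of $G$ is reduced and isolated. The orbit map from $\Gamma$ therefore factors through this point.
\end{proof}

\subsection*{Balanced configurations}

Fix $a\geq1$. For an infinite field $L$ put $J_L=L(t_1,\dots,t_{d-1})[u]/(u^a)$. A \emph{configuration} $(W,M)$ over $L$ consists of a finite-dimensional $L$-vector space $W\neq0$ and a $J_L$-submodule $M\subset W\otimes_LJ_L$. Write $|M|$ for the length of $M$, and set
\[
\rho=\frac{|M|}{\dim W},\qquad \beta(B)=|M\cap(B\otimes J_L)|\quad\text{for $L$-subspaces }B\subset W.
\]
We call $\rho$ the \emph{density}. The configuration is \emph{balanced} if $\beta(B)\leq\rho\dim B$ for all $B$. A subquotient $B'/B$ of $W$ becomes a configuration by taking the image of $M\cap(B'\otimes J_L)$. If a balanced configuration is a direct sum, then all summands are balanced of density $\rho$.

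We have $\beta(B+B')+\beta(B\cap B')\geq\beta(B)+\beta(B')$, so there is a largest subspace maximizing $\beta(B)/\dim B$. Passing to the quotient and repeating gives the \emph{canonical filtration} of $W$. Its factors are balanced with decreasing densities, and it is determined by the function $\beta$. An endomorphism $\phi$ of $W$ that preserves $M$ also preserves this filtration, because $1+c\phi$ is an automorphism of $(W,M)$ for general $c\in L$.

Suppose that $L$ is the fraction field of a discrete valuation ring $O$, with uniformizer $\varpi$ and infinite residue field $\bar L$. Let $O'\subset L(t_1,\dots,t_{d-1})$ be the ring of the Gauss valuation. For an $O$-lattice $\Lambda\subset W$ put $\Lambda'=\Lambda\otimes_OO'[u]/(u^a)$. The \emph{reduction} of $(W,M)$ along $\Lambda$ is the configuration over $\bar L$ given by
\[
\bar W=\Lambda/\varpi\Lambda,\qquad \bar M=(M\cap\Lambda')/\varpi(M\cap\Lambda').
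\]
It has the same density. We denote its function $\beta$ by $\bar\beta$.

\begin{lemma}\label{lem:lattice}
Let $(W,M)$ be balanced and let $L$ have characteristic zero.
\begin{enumerate}[(1),nosep]
\item The configuration stays balanced over every extension field of $L$.
\item Let $O$ be as above. Every non-empty set $\mathcal S$ of lattices contains a lattice $\Lambda$ such that $\bar\beta(B)\leq\rho\dim B$ for all $B\subset\bar W$ whose preimage in $\Lambda$ belongs to $\mathcal S$. In particular some lattice has balanced reduction.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $n=\dim W$ and $N=|M|$. Using the basis $1,u,\dots,u^{a-1}$ and clearing denominators, choose a Pl\"ucker vector $\sigma\in\bigwedge^N(W^{\oplus a})\otimes L[t_1,\dots,t_{d-1}]$ for $M$. It lies in a finite-dimensional representation of $\mathrm{SL}(W)$. For a one-parameter subgroup with weight spaces $W^j$, the least weight occurring in $\sigma$ is
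\[
\sum_j j\,\big(\beta(W^{\geq j})-\beta(W^{>j})\big).
\]
By summation by parts, these numbers are all $\leq0$ if and only if $(W,M)$ is balanced. By the Hilbert--Mumford criterion, which holds over a perfect field \cite[Cor.~4.3]{Ke}, this means that $f(\sigma)\neq0$ for some homogeneous invariant polynomial $f$ of degree $e>0$. The last condition is insensitive to field extension, which gives (1).

Fix a basis of $W$, with wedge product $\omega$. We may take $f$ to have integer coefficients in this basis. Let $v$ be the valuation. For a lattice $\Lambda$, let $v_\Lambda(\omega)$ and $v_\Lambda(\sigma)$ be the least valuations of the coordinates of $\omega$ and $\sigma$ in a basis of $\Lambda$, and set
\[
\hgt(\Lambda)=N\,v_\Lambda(\omega)-n\,v_\Lambda(\sigma)\in\Z .
\]
We have $f(g\sigma)=\det(g)^{eN/n}f(\sigma)$ for $g\in\mathrm{GL}_n(L)$. Taking for $g$ the change of coordinates to a basis of $\Lambda$ gives $\frac{eN}{n}v_\Lambda(\omega)+v(f(\sigma))\geq e\,v_\Lambda(\sigma)$. Thus $\hgt$ is bounded below, and we choose $\Lambda\in\mathcal S$ of least height.

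Let $\Lambda_1\subset\Lambda$ be the preimage of $B$. Its colength is $n-\dim B$, and the colength of $M\cap\Lambda_1'$ in $M\cap\Lambda'$ is $N-\bar\beta(B)$. Passing to $\Lambda_1$ lowers $v_\Lambda(\omega)$ and $v_\Lambda(\sigma)$ by these two numbers respectively. Hence $\hgt(\Lambda_1)-\hgt(\Lambda)=N\dim B-n\bar\beta(B)$, and this is non-negative if $\Lambda_1\in\mathcal S$.
\end{proof}

\subsection*{Sheaves on the generic multiple hyperplane}

Let $x_0,\dots,x_d$ be coordinates on $\PP^d_\kappa$, put $y_i=x_i/x_d$, and let $L=\kappa(y_0,\dots,y_{d-1})$. The letter $H$ always denotes the generic hyperplane
\[
x_0+t_1x_1+\dots+t_dx_d=0,
\]
defined over $\kappa(t_1,\dots,t_d)$. Let $E$ be a torsion-free sheaf on $\PP^d_\kappa$, with generic stalk $W$. Then $E|_H$ is torsion-free, and $E|_{aH}$ is pure, being an iterated extension of twists of $E|_H$. With $u=y_0+t_1y_1+\dots+t_{d-1}y_{d-1}+t_d$, the local ring of $aH$ at its generic point is $J_L$. Taking generic stalks therefore identifies saturated subsheaves $F_M\subset E|_{aH}$ with submodules $M\subset W\otimes_LJ_L$, and $\alpha(F_M)=|M|$.

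We call $(E,M)$ a \emph{pair}, and say that it is balanced if $(W,M)$ is. Its \emph{excess} is
\[
\delta(E,M)=P_\ell(F_M)-|M|\,p_\ell(E|_{aH}).
\]
Thus $E|_{aH}$ is $\ell$-semistable if and only if $\delta(E,M)\leq0$ for all $M$. If $E_B\subset E$ is the saturated subsheaf with generic stalk $B$, then $\beta(B)$ is the multiplicity of $F_M\cap E_B|_{aH}$. In particular neither $\beta$ nor $\delta$ depends on the coordinates.

\begin{lemma}\label{lem:devissage}
Let $(E,M)$ be a pair of positive excess and $0=W_0\subsetneq\dots\subsetneq W_s=W$ a filtration. Let $E_i=E_{W_i}$, and let $(G_i,M_i)$ be the induced pair on $G_i=E_i/E_{i-1}$, of density $\rho_i$. Then some $(G_i,M_i)$ has positive excess in each of the following cases:
\begin{enumerate}[(a),nosep]
\item the $\rho_i$ are non-increasing and $p_\ell(E_i)\leq p_\ell(E)$ for all $i\geq1$;
\item the $p_\ell(G_i)$ are non-increasing and $\beta(W_i)\leq\rho\dim W_i$ for all $i$;
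\item the $\rho_i$ are all equal, or the $p_\ell(G_i)$ are all equal.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $n_i=\rk G_i$ and $\gamma_i=p_\ell(G_i|_{aH})-p_\ell(E|_{aH})$, so that $\sum n_i\gamma_i=0$. The $i$-th factor of the induced filtration of $F_M$ is contained in $F_{M_i}$. Hence
\[
\delta(E,M)\leq\sum_i\delta(G_i,M_i)+\sum_in_i\rho_i\gamma_i .
\]
The last sum vanishes in case (c). Summation by parts rewrites it in two ways:
\[
\sum_{i<s}(\rho_i-\rho_{i+1})\sum_{j\leq i}n_j\gamma_j
=\sum_{i<s}(\gamma_i-\gamma_{i+1})\big(\beta(W_i)-\rho\dim W_i\big).
\]
The left side is $\leq0$ in case (a), and the right side is $\leq0$ in case (b).
\end{proof}

Now let $R$ be a discrete valuation ring with uniformizer $\varpi$, fraction field $K$ and residue field $\kappa$. Let $O$ be the local ring of $\PP^d_R$ at the generic point of the closed fibre.

\begin{lemma}\label{lem:specialize}
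Let $(E,M)$ be a pair over $K$ and $\Lambda\subset W$ an $O$-lattice. The sections of $E$ lying in $\Lambda$ form an $R$-flat coherent extension $\cE$ of $E$ to $\PP^d_R$. Its closed fibre $\bar E$ is torsion-free with generic stalk $\bar W$, and $\delta(\bar E,\bar M)\geq\delta(E,M)$.
\end{lemma}
\begin{proof}
The construction is Langton's \cite{Lt}. On a standard chart with ring $A$, regard $E$ as an $A_K$-module. Embed it in $A_K^n$, where $n=\rk E$, and rescale so that $\Lambda\subset O^n$. Then $\cE=E\cap\Lambda\subset(A_K\cap O)^n=A^n$ is finitely generated. Its localization at $(\varpi)$ is $\Lambda$, and $\cE/\varpi\cE$ injects into $\Lambda/\varpi\Lambda$. This proves the assertions about $\cE$ and $\bar E$.

It follows that $\cE|_{aH}$ is flat over the Gauss valuation ring of $K(t_1,\dots,t_d)$. The flat limit of $F_M$ in it is a subsheaf of $\bar E|_{aH}$ with generic stalk $\bar M$, so it is contained in $F_{\bar M}$. This gives the inequality.
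\end{proof}

\section{The restriction theorem for $\ell$-semistability}

Call a torsion-free sheaf $E$ on $\PP^d$ \emph{$a$-bad} if $E$ is $\ell$-semistable and $E|_{aH}$ is not. We first show that a counterexample to Theorem~\ref{thm:main} produces an $a$-bad sheaf of rank $\leq r$, and that this sheaf can be taken to be equivariant. We then rule out equivariant bad sheaves.

\subsection*{Reduction to projective space}

\begin{prop}\label{prop:reduction}
Suppose that $\PP^d_k$ carries no $a$-bad sheaf of rank $\leq r$. Let $E$ be an $\ell$-semistable sheaf of dimension $d$ on $X$ with $r(E)\leq r$. Then $E|_D$ is $\ell$-semistable for a general $D\in|\cO_X(a)|$.
\end{prop}
\begin{proof}
Let $Y$ be the scheme-theoretic support of $E$. Choose $d+1$ sections of $\cO_X(1)$ that define a finite morphism $\pi:Y\to\PP^d$. The functor $\pi_*$ is exact and preserves purity and Hilbert polynomials. The sheaves $E|_D$, with $D$ an $E$-regular member of $|\cO_X(a)|$, form a flat family. By openness it is enough to prove that the pure sheaf $E|_{\pi^{-1}(aH)}$ is $\ell$-semistable.

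Suppose it is not. A saturated destabilizing subsheaf gives a pair $(\pi_*E,M)$ of positive excess, in which $M$ is stable under the finite $L$-algebra $A=\prod_\eta\cO_{Y,\eta}$. The canonical filtration consists of $A$-submodules, so it comes from subsheaves of $E$. By Lemma~\ref{lem:devissage}(a) one of its factors has positive excess. Renaming, we have a balanced pair $(G,M)$ of positive excess, where $M$ is $A$-stable and the generic stalk $W$ is a subquotient of the $A$-module $\bigoplus_\eta E_\eta$.

Let $L_1/L$ be a finite Galois extension that splits all residue fields of $A$. The primitive idempotents of $A\otimes_LL_1$ decompose $W\otimes_LL_1$. Each composition factor $k(\eta)$ of $W$ contributes one dimension to each summand lying over $\eta$. So all summands have dimension $\leq r$.

To make this decomposition global we dilate around a point. Choose the coordinates so that the normalization of $\PP^d$ in $L_1$ is \'etale over $y_0=\dots=y_{d-1}=0$. Then $L_1$ embeds over $L$ in the fraction field of $k[[y_0,\dots,y_{d-1}]]$. Extend the ground field to $K=k(\lambda)$, let $R=k[\lambda]_{(\lambda)}$, and take the model $\PP^d_R$ with affine coordinates $y_i'=y_i/\lambda$. The completion $\hat O$ of $O$ has fraction field
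\[
\hat L=k(y_0',\dots,y_{d-1}')((\lambda)),
\]
and the substitution $y_i=\lambda y_i'$ embeds $L_1$ in $\hat L$.

By Lemma~\ref{lem:lattice}(1), over $\hat L$ the configuration $(W,M)$ is a direct sum of balanced configurations of equal density and of dimension $\leq r$. By Lemma~\ref{lem:lattice}(2) each summand has an $\hat O$-lattice with balanced reduction. The sum of these lattices is the completion of an $O$-lattice, which has the same reduction. Lemma~\ref{lem:specialize} now yields a pair over $k$ of positive excess whose configuration is a direct sum of balanced configurations of equal density and of dimension $\leq r$.

By Lemma~\ref{lem:devissage}(c) there is then a balanced pair over $k$ of rank $\leq r$ and positive excess. Apply Lemma~\ref{lem:devissage}(b) to the $\ell$-Harder--Narasimhan filtration of its sheaf. One of the factors is $a$-bad, a contradiction.
\end{proof}

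\begin{lemma}\label{lem:monotone}
Let $E$ be torsion-free on $\PP^d$. If $E|_{aH}$ is $\ell$-semistable, then so is $E|_{(a+1)H}$.
\end{lemma}
\begin{proof}
Work over the field of definition of $H$, and let $I$ be the ideal of $H$. Let $F\subset E|_{(a+1)H}$ be a non-zero subsheaf, with preimage $G\subset E$. Define its layers $F_0\subset\dots\subset F_a\subset E|_H$ by $F_i(-i)=(G\cap I^iE)/(G\cap I^{i+1}E)$. For $0\leq j\leq a$ put
\[
G^j=G+I^{-1}(G\cap I^{j+1}E),\qquad F^j=G^j/I^aE\subset E|_{aH}.
\]
We have $G^j+I^jE=G+I^jE$ and $G^j\cap I^jE=I^{-1}(G\cap I^{j+1}E)$. So the layers of $F^j$ are those of $F$ with $F_j$ omitted, and
\[
P_\ell(F^j)(T)=\sum_{i<j}P_\ell(F_i)(T-i)+\sum_{i>j}P_\ell(F_i)(T-i+1).
\]
Since $P_\ell(F)(T)=\sum_iP_\ell(F_i)(T-i)$, it follows that
\begin{equation}\label{eq:layers}
\sum_{j=1}^aP_\ell(F)(T+j)=\sum_{j=0}^aP_\ell(F^j)(T+j).
\end{equation}
Put $s=\alpha(F)$ and $f=p_\ell(E|_{aH})$. The multiplicities $s_j=s-\rk F_j$ of the $F^j$ are non-increasing with sum $as$, while $f(T+j)$ increases with $j$. By the hypothesis and Chebyshev's sum inequality, \eqref{eq:layers} is at most
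\[
\sum_{j=0}^as_jf(T+j)\leq\frac{as}{a+1}\sum_{j=0}^af(T+j)=s\sum_{j=1}^ap_\ell(E|_{(a+1)H})(T+j).
\]
The last equality is \eqref{eq:layers} for the sheaf $E|_{(a+1)H}$ itself. A sum of translates of a truncated polynomial has the same sign as that polynomial. Hence $P_\ell(F)\leq s\,p_\ell(E|_{(a+1)H})$.
\end{proof}

\subsection*{Reduction to equivariant sheaves}

Let $\Bor\subset\mathrm{GL}_{d+1}$ be the Borel subgroup whose Lie algebra is spanned by the vector fields $x_j\partial_i$ with $i\leq j$, where $\partial_i=\partial/\partial x_i$.

\begin{prop}\label{prop:borel}
If $\PP^d_k$ carries an $a$-bad sheaf of rank $\leq r$, then it carries a $\Bor$-equivariant one.
\end{prop}
\begin{proof}
Refine the Gieseker Harder--Narasimhan filtration of a bad sheaf to a filtration with Gieseker-stable factors. All factors have the same $p_\ell$, so one of them is bad by Lemma~\ref{lem:devissage}(c). Let $\mathbf M$ be the projective moduli space of Gieseker-semistable sheaves containing this factor. It is a good quotient $Q\to\mathbf M$ of an open subscheme of a Quot scheme, and the closed orbits in $Q$ are those of the polystable sheaves \cite[Sect.~4.3]{HL}. The group $\Bor$ acts compatibly on $Q$ and $\mathbf M$.

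The points $(E,H')\in Q\times(\PP^d)^\vee$ for which $E|_{aH'}$ is $\ell$-semistable form an open set. Its image in $Q$ is open, so the bad sheaves form a closed subset $Z\subset Q$, invariant under both groups. The image of $Z$ in $\mathbf M$ is closed and non-empty. By Borel's fixed point theorem it contains a $\Bor$-fixed point. The closed orbit over that point lies in $Z$. We obtain a polystable bad sheaf that is isomorphic to all its $\Bor$-translates.

One of its stable summands $E$ is bad. The translates of $E$ fall into finitely many isomorphism classes and $\Bor$ is connected, so they are all isomorphic to $E$. Since $E$ is simple, the couples $(g,\varphi)$ with $g\in\Bor$ and $\varphi:E\cong g^*E$ form a central extension of $\Bor$ by $\Gm$, which acts on $E$. This is a connected solvable linear group, so it is the semidirect product of a maximal torus and its unipotent radical. Hence it has a character that is the identity on the central $\Gm$. The kernel of this character maps isomorphically to $\Bor$.
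\end{proof}

\subsection*{Sheaves equivariant under shears}

Let $U=U_1\times\dots\times U_d\cong\mathbb G_{\mathrm a}^d$ be the subgroup of $\Bor$ consisting of the substitutions
\[
x_0\mapsto x_0+\tau_1x_1+\dots+\tau_dx_d,
\]
the other coordinates being fixed. It is defined over $\Z$. Put $H_0=\{x_0=0\}$.

Let $E$ be a $U$-equivariant torsion-free sheaf over a field $\kappa$. The generic hyperplane is a $U$-translate of $H_0$. So $E|_{aH_0}$ is pure, and it is $\ell$-semistable if and only if $E|_{aH}$ is. The chart $x_d\neq0$ is a trivial $U_d$-torsor over its intersection with $H_0$. Over this chart we therefore have
\[
E=E_0[y_0],
\]
where $E_0$ is the $\kappa[y_1,\dots,y_{d-1}]$-module of $U_d$-invariant sections, isomorphic to $E|_{H_0}$. The groups $U_j$ commute with $U_d$ and so preserve $E_0$. Thus $\tau\in U_j$ acts by
\begin{equation}\label{eq:action}
e\,f(y_0)\longmapsto\sum_{i\geq0}\tau^i\,\vartheta_j^{[i]}(e)\,f(y_0+\tau y_j),\qquad e\in E_0,
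\end{equation}
for certain module endomorphisms $\vartheta_j^{[i]}$ of $E_0$. Here $y_d=1$, and $\vartheta_d^{[i]}=0$ for $i>0$. In characteristic zero $\vartheta_j^{[i]}=\vartheta_j^i/i!$, where $\vartheta_j=\vartheta_j^{[1]}$. Consider the condition
\begin{equation}\tag{$N_q$}
\vartheta_j^{[i]}=0\quad\text{for all } i\geq q \text{ and } m\leq j\leq d.
\end{equation}
It passes to equivariant subquotients. The description \eqref{eq:action} is valid over any base ring, so $(N_q)$ also passes to the closed fibre of a flat equivariant model over a discrete valuation ring.

Let $V$ be the generic stalk of $E_0$, a vector space over $\kappa(H_0)$. The generic stalk of $E|_{aH_0}$ is $V[y_0]/(y_0^a)$.

\begin{lemma}\label{lem:constant}
Assume that $E$ is $\ell$-semistable. Let $0\neq C\subset V$ be a subspace stable under all $\vartheta_j^{[i]}$ with $j\geq m$. Then the saturated subsheaf $F\subset E|_{aH_0}$ with generic stalk $C[y_0]/(y_0^a)$ satisfies $p_\ell(F)\leq p_\ell(E|_{aH_0})$.
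\end{lemma}
\begin{proof}
We may assume that $\kappa$ is algebraically closed. Let $E'\subset E$ be the saturated subsheaf with generic stalk $C\otimes_{\kappa(H_0)}L$. By \eqref{eq:action} it is invariant under $U'=U_m\times\dots\times U_d$. Hence $Q=E/E'$ and $S=Q^{\vee\vee}/Q$ are $U'$-equivariant.

The sheaf $F$ contains $E'|_{aH_0}$, and the quotient $\mathcal T$ is a subsheaf of $Q|_{aH_0}$ of dimension $<d-1$. As $Q^{\vee\vee}|_{aH_0}$ is pure,
\[
\mathcal T\subset\Ker\big(Q|_{aH_0}\to Q^{\vee\vee}|_{aH_0}\big)\cong\Ker\big(x_0^a:S(-a)\to S\big).
\]
So every component $Z$ of $\Supp\mathcal T$ lies in $H_0$ and is the closure of an associated point of $S$. There are finitely many associated points and $U'$ is connected, so $Z$ is $U'$-invariant. This forces $x_0=x_m=\dots=x_d=0$ on $Z$. Thus $\dim\mathcal T\leq m-2$, and $\mathcal T=0$ if $m=1$. It follows that $p_\ell(F)=p_\ell(E'|_{aH_0})\leq p_\ell(E|_{aH_0})$.
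\end{proof}

The next lemma is the source of the binomial coefficient. Its proof is a dimension estimate for graded modules over a Heisenberg algebra. For $m=2$ the estimate follows from McCoy's theorem on quasi-commutative matrices \cite{Mc}, and for $q=1$ from a result of Burde \cite{Bu}.

\begin{lemma}\label{lem:heisenberg}
A $\Bor$-equivariant torsion-free sheaf $E$ on $\PP^d_k$ with $\rk E<\binom{q+m}{m}$ satisfies $(N_q)$.
\end{lemma}
\begin{proof}
The translations of the chart $x_d\neq0$ form a normal subgroup of $\Bor$. So on this chart $E=\mathsf V\otimes_kk[y_0,\dots,y_{d-1}]$, where the space $\mathsf V$ of translation-invariant sections is a representation of $\Bor$ of dimension $\rk E$. Fix $j$ with $m\leq j<d$. For $1\leq i\leq m-1$, let $\mathsf x_i$, $\mathsf y_i$ and $\mathsf z$ be the operators on $\mathsf V$ given by $x_i\partial_0$, $x_j\partial_i$ and $x_j\partial_0$. Then $[\mathsf y_i,\mathsf x_i]=\mathsf z$, and all other pairs of these operators commute. The operator $\mathsf z$ is nilpotent, and $\vartheta_j$ is its linear extension. The torus scaling $x_1,\dots,x_{m-1}$ grades $\mathsf V$ by $\Z^{m-1}$. The weights of $\mathsf x_i$, $\mathsf y_i$ and $\mathsf z$ are $e_i$, $-e_i$ and $0$.

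Suppose that $\mathsf z^q\neq0$. For $0\leq s\leq q$ let $\Sigma_s\subset\Z^{m-1}$ be the set of weights of $\mathsf z^{q-s}\mathsf V$. For a multi-index $\nu$ with $|\nu|\leq s$ we have
\[
(\operatorname{ad}\mathsf y)^\nu\big(\mathsf x^\nu\mathsf z^{q-|\nu|}\big)=\nu!\,\mathsf z^q\neq0 .
\]
In particular $\mathsf x^\nu\mathsf z^{q-|\nu|}w\neq0$ for some weight vector $w$. The vectors $\mathsf x^\gamma\mathsf z^{q-|\nu|}w$ with $0\leq\gamma\leq\nu$ are then non-zero, and they lie in $\mathsf z^{q-s}\mathsf V$. So $\Sigma_s$ contains a translate of the box $\{\gamma:0\leq\gamma\leq\nu\}$ whenever $|\nu|\leq s$.

Consequently no non-zero polynomial of degree $\leq s$ vanishes on $\Sigma_s$. Indeed, if $\nu$ is the exponent of one of its monomials of top degree, then its iterated finite difference of order $\nu$ is a non-zero constant, so the polynomial cannot vanish on such a box. Therefore $\#\Sigma_s\geq\binom{s+m-1}{m-1}$. As $\mathsf z$ is nilpotent of weight zero, every weight in $\Sigma_s$ occurs in $\mathsf z^{q-s}\mathsf V/\mathsf z^{q-s+1}\mathsf V$. Hence
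\[
\rk E\geq\sum_{s=0}^q\binom{s+m-1}{m-1}=\binom{q+m}{m},
\]
a contradiction.
\end{proof}

\subsection*{The case of prime power degree}

Let $q$ be a power of a prime $p$. If $q=1$, any prime will do.

\begin{lemma}\label{lem:charp}
Over a field of characteristic $p$, no $U$-equivariant sheaf satisfying $(N_q)$ is $q$-bad.
\end{lemma}
\begin{proof}
Let $E$ be torsion-free, $\ell$-semistable and $U$-equivariant, and assume $(N_q)$. Let $F\subset E|_{qH_0}$ be the maximal destabilizing subsheaf, with generic stalk $M\subset V[y_0]/(y_0^q)$. The Frobenius kernel $\Gamma=\{\tau_1^q=\dots=\tau_d^q=0\}\subset U$ fixes $x_0^q$. So it acts on $qH_0$, and it preserves $F$ by Lemma~\ref{lem:rigid}.

Invariance under $\Gamma\cap U_d$ says that $M$ is stable under the Hasse derivatives $\partial^{[i]}$ in $y_0$ for $i<q$. The constant term of $e\in M$ is $\sum_{i<q}(-y_0)^i\partial^{[i]}e$, so it lies in $M$. Applying this to the derivatives of $e$, we see that all coefficients of $e$ lie in $M$. Thus $M=C[y_0]/(y_0^q)$ with $C=M\cap V$.

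By \eqref{eq:action}, invariance under $\Gamma\cap U_j$ gives $\vartheta_j^{[i]}C\subset C$ for $i<q$. If $j\geq m$, the same holds for $i\geq q$ by $(N_q)$. By Lemma~\ref{lem:constant}, $F$ does not destabilize.
\end{proof}

\begin{prop}\label{prop:primepower}
Over $k$, no $U$-equivariant sheaf satisfying $(N_q)$ is $q$-bad.
\end{prop}
\begin{proof}
Suppose that $E$ is such a sheaf, and let $F_M\subset E|_{qH}$ be the maximal destabilizing subsheaf. An element $g\in U(k)$ acts on $\PP^d$ and on its dual. It therefore acts on $qH$ and on $E|_{qH}$, semilinearly over $k(t_1,\dots,t_d)$, and it preserves $F_M$ by uniqueness. So $\beta(gB)=\beta(B)$ for all $B\subset W$, and the canonical filtration is $U$-invariant. By Lemma~\ref{lem:devissage}(a) we may replace $(E,M)$ by one of its factors. Now $(E,M)$ is a balanced pair of positive excess, and $E$ is $U$-equivariant and satisfies $(N_q)$. We no longer assume that $E$ is semistable.

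These data are defined over a finitely generated subfield $K\subset k$, and we work over $K$ from now on. Write $K$ as a finite extension of a rational function field over $\Q$, and extend the $p$-adic Gauss valuation. This gives a discrete valuation ring $R$ with fraction field $K$ and residue field $\kappa$ of characteristic $p$.

Let $\nabla^{[\nu]}$ be the coefficient of $\tau^\nu$ in the action of $U$. These operators act on the spaces $H^0(E(n))$, on $W$ and on $L$. They satisfy the Leibniz rule for Hasse derivatives and preserve $O\subset L$. A product of two of them is an integer multiple of a third. Let $\mathcal S$ be the set of $O$-lattices in $W$ that are stable under all $\nabla^{[\nu]}$.

The set $\mathcal S$ is non-empty. To see this, choose $n$ with $E(n)$ globally generated. Only finitely many $\nabla^{[\nu]}$ are non-zero on $H^0(E(n))$. Apply them all to a basis, divide by the invariant $x_d^n$, and take the $O$-span.

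For $\Lambda\in\mathcal S$, the model $\cE$ of Lemma~\ref{lem:specialize} is $U_R$-equivariant, because each
\[
H^0(\cE(n))=\{s\in H^0(E(n)): s/x_d^n\in\Lambda\}
\]
is stable under the $\nabla^{[\nu]}$. Choose $\Lambda\in\mathcal S$ as in Lemma~\ref{lem:lattice}(2). Then $(\bar E,\bar M)$ has positive excess, and $\bar E$ is $U_\kappa$-equivariant and satisfies $(N_q)$.

By Lemma~\ref{lem:rigid} the $\ell$-Harder--Narasimhan filtration of $\bar E$ is $U_\kappa$-invariant. If $B\subset\bar W$ is the generic stalk of one of its steps, then the preimage of $B$ in $\Lambda$ lies in $\mathcal S$. Hence $\bar\beta(B)\leq\rho\dim B$. By Lemma~\ref{lem:devissage}(b) some factor of this filtration is $q$-bad. It is equivariant and satisfies $(N_q)$, contrary to Lemma~\ref{lem:charp}.
\end{proof}

\subsection*{The case $a\geq r$}

In characteristic zero the vector fields $x_j\partial_0$ are not tangent to $aH_0$. When the rank is at most $a$, a grading allows us to correct them.

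\begin{prop}\label{prop:rank}
Over $k$, no $\Bor$-equivariant sheaf of rank $\leq a$ is $a$-bad.
\end{prop}
\begin{proof}
Let $E$ be torsion-free, $\ell$-semistable and $\Bor$-equivariant, of rank $\leq a$. Put $P^\circ=\PP^d\setminus\{(1:0:\dots:0)\}$, and regard $E|_{P^\circ}$ as a sheaf on $H_0$ through the affine projection $P^\circ\to H_0$. The subgroup $\Gm\subset\Bor$ that scales $x_0$ defines a grading $\bigoplus_nE^n$ of this sheaf, with $x_0$ in degree one. For $1\leq j\leq d$, the vector field $x_j\partial_0$ acts by an $\cO_{H_0}$-linear operator $\nabla_j$ of degree $-1$. By \eqref{eq:action},
\[
\nabla_j=y_j\,\partial/\partial y_0+\vartheta_j\quad\text{on }V[y_0].
\]

We first arrange that the degrees occurring in $E|_{H_0}$ lie in $[0,a-1]$. This sheaf is torsion-free, so they are the degrees of $V$, and there are at most $a$ of them. Suppose that some integer $c$ between two of them does not occur. Each $\vartheta_j$ has degree $-1$, so it preserves both $V^{<c}$ and $V^{>c}$. On the chart $x_j\neq0$ we have $E=(\Ker\nabla_j)[x_0/x_j]$, and we split $E$ there by splitting $\Ker\nabla_j$ into its parts of degree $<c$ and $>c$. Generically $\Ker\nabla_j=\exp(-y_0\vartheta_j/y_j)V$, so these splittings agree. They give a decomposition of $E|_{P^\circ}$ into two graded summands stable under all $\nabla_j$. Lowering the grading of the second summand by one shortens the gap, and the $\nabla_j$ still have degree $-1$. After finitely many such steps and an overall shift, the degrees lie in $[0,a-1]$.

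Now $E^n=0$ for $n<0$, and for $n\geq a$ the sections of $E^n$ vanish on $H_0$. We may therefore define $\cO_{H_0}$-linear operators
\[
\psi_j=\begin{cases}\nabla_j&\text{on }E^n,\ n<a,\\ \nabla_j-a\,x_j/x_0&\text{on }E^n,\ n\geq a.\end{cases}
\]
On the chart $x_i\neq0$ put $z=x_0/x_i$. For a section $e$ of $E^n$ we have
\[
\psi_j(z^ae)=z^a\nabla_je,\qquad \psi_j(ze)-z\psi_j(e)=c_n\,\frac{x_j}{x_i}\,e,
\]
where $c_{a-1}=1-a$ and $c_n=1$ otherwise. By the first formula $\psi_j$ acts on $E|_{aH_0}$. The maximal destabilizing subsheaf $F\subset E|_{aH_0}$ is graded, by Lemma~\ref{lem:rigid}. By the second formula, the map $F\to E|_{aH_0}/F$ induced by $\psi_j$ is $\cO_{aH_0}$-linear, and so it is zero. Thus the generic stalk $M\subset V[y_0]/(y_0^a)$ of $F$ is graded and stable under all $\psi_j$.

For $v\in V$ of degree $n-i$, the operator $\psi_d$ sends $vy_0^i$ to $i\,vy_0^{i-1}$ if $n<a$, and to $(i-a)\,vy_0^{i-1}$ if $n\geq a$. In each degree $n$, the eigenvalues of $y_0\psi_d$ therefore separate the powers of $y_0$. So $M=\bigoplus_{i<a}C_iy_0^i$ with graded subspaces $C_i\subset V$. For $0<i<a$, multiplication by $y_0$ gives $C_{i-1}\subset C_i$, and $\psi_d$ gives $C_i\subset C_{i-1}$. Hence $M=C[y_0]/(y_0^a)$ for a single subspace $C$, which is stable under $\vartheta_j=\psi_j-y_j\psi_d$. By Lemma~\ref{lem:constant}, $F$ does not destabilize.
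\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:reduction} it suffices to show that $\PP^d_k$ carries no $a$-bad sheaf of rank $\leq r$. In case (2) this follows from Propositions~\ref{prop:borel} and~\ref{prop:rank}. In case (1), an $a$-bad sheaf is $q$-bad by Lemma~\ref{lem:monotone}. Proposition~\ref{prop:borel} then gives a $\Bor$-equivariant $q$-bad sheaf of rank $\leq r<\binom{q+m}{m}$. It satisfies $(N_q)$ by Lemma~\ref{lem:heisenberg}, which contradicts Proposition~\ref{prop:primepower}.
\end{proof}

\begin{cor}
Let $E$ be any pure sheaf of dimension $d>\ell$ on $X$ with $r(E)\leq r$, and let $a$ be as in Theorem~\ref{thm:main}. For a general $D\in|\cO_X(a)|$, the $\ell$-Harder--Narasimhan filtration of $E$ restricts to that of $E|_D$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm:main} to each factor. Restriction preserves the order of their reduced truncated Hilbert polynomials.
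\end{proof}

\begin{remark}
In characteristic $p$, multiple hyperplanes cannot give a bound in terms of the rank. The $e$-th Frobenius pull-back of $T_{\PP^2}$ is slope-stable and splits on a line as $\cO(2p^e)\oplus\cO(p^e)$. Its restriction to $aH$ is destabilized by $\cO_H(2p^e-a+1)$ whenever $p^e\geq a$.
\end{remark}

\section{Application: the optimal degree}

It remains to construct the examples and to compare them with Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\Pi\subset\PP^d$ be a linear subspace of dimension $m$. Let $V=H^0(\cO_\Pi(a))$, of dimension $r=\binom{a+m}{a}$. Define a torsion-free sheaf $E$ of rank $r$ by the evaluation sequence
\begin{equation}\label{eq:example}
0\to E\to V\otimes\cO_{\PP^d}\to\cO_\Pi(a)\to0 .
\end{equation}
Its degree is $-1$ if $\ell=1$, and $0$ otherwise.

Let $F\subset E$ have rank $s$ with $0<s<r$, and let $F'$ be its saturation in $V\otimes\cO$. If $\deg F'<0$, then the slope of $F$ is at most $-1/s$, which is less than the slope of $E$. Otherwise the Pl\"ucker coordinates of $F'$ are constant, so $F'=C\otimes\cO$ for a subspace $C\subset V$. The image of $C\otimes\cO$ in $\cO_\Pi(a)$ is non-zero, so it has dimension $m$ and multiplicity one. Hence
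\[
p_\ell(F)\leq p_\ell(\cO)-\frac{T^m}{m!\,s}<p_\ell(\cO)-\frac{T^m}{m!\,r}=p_\ell(E).
\]
Thus $E$ is $\ell$-stable.

Let $D=\{f=0\}$ be a hypersurface of degree $\leq a$ that does not contain $\Pi$. Then \eqref{eq:example} stays exact on $D$. A non-zero multiple of $f|_\Pi$ in $V$ spans a subsheaf $\cO_D\subset E|_D$. The difference $p_\ell(\cO_D)-p_\ell(E|_D)$ is a positive multiple of the Hilbert polynomial of $\cO_{\Pi\cap D}(a)$. That polynomial has degree $m-1$ and so survives the truncation. Hence $E|_D$ is not $\ell$-semistable. By openness the same holds when $D$ contains $\Pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:optimal}]
If $b\geq2$, then $\binom{b-1+m}{m}\leq r$, and Theorem~\ref{thm:sharp} gives a counterexample in degree $b-1$. So $a_{\rm opt}\geq b$. Theorem~\ref{thm:main}(1) gives $a_{\rm opt}\leq q$, where $q$ is the least prime power $\geq b$. If $m=1$, then $b=r$ and Theorem~\ref{thm:main}(2) applies. Finally $b\sim(m!\,r)^{1/m}$ as $r\to\infty$, and $q/b\to1$ by the prime number theorem.
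\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gieseker}]
A Gieseker-semistable sheaf of dimension $d$ is $(d-1)$-semistable, and in dimension $d-1$ the two notions coincide. So the first statement is Theorem~\ref{thm:main}(2) with $\ell=d-1$. A $(d-1)$-stable sheaf is Gieseker-stable, so the second is Theorem~\ref{thm:sharp} with $\ell=d-1$ and $a=r-1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} V. Balaji and J. Koll\'ar, \emph{Restrictions of stable bundles}, arXiv:1102.0263.

\bibitem{Bu} D. Burde, \emph{On a refinement of Ado's theorem}, Arch. Math. 70 (1998).

\bibitem{ES} P. Eakin and A. Sathaye, \emph{Prestable ideals}, J. Algebra 41 (1976).

\bibitem{Fl} H. Flenner, \emph{Restrictions of semistable bundles on projective varieties}, Comment. Math. Helv. 59 (1984).

\bibitem{Ha} R. Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966).

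\bibitem{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).

\bibitem{Ko} M. Kool, \emph{Fixed point loci of moduli spaces of sheaves on toric varieties}, arXiv:0810.0418.

\bibitem{La04} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004).

\bibitem{La10} A. Langer, \emph{A note on restriction theorems for semistable sheaves}, arXiv:0905.4606.

\bibitem{La26} A. Langer, \emph{Intersection theory and Chern classes on normal varieties II}, arXiv:2611.21118.

\bibitem{Lt} S. Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem{Ma} M. Maruyama, \emph{Boundedness of semi-stable sheaves of small ranks}, Nagoya Math. J. 78 (1980).

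\bibitem{Mc} N. H. McCoy, \emph{On quasi-commutative matrices}, Trans. Amer. Math. Soc. 36 (1934).

\bibitem{MR} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).

\bibitem{P21} M. Pavel, \emph{Moduli spaces of slope-semistable pure sheaves}, arXiv:2105.09395.

\bibitem{P22} M. Pavel, \emph{Restriction theorems for semistable sheaves}, arXiv:2204.01762.

\bibitem{Ti} C. Tipler, \emph{Stable toric sheaves. I: Chern classes}, arXiv:2510.14651.

\end{thebibliography}

\end{document}
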